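\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\new{}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\PMF}{\mathcal{PMF}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{On domains with continuous boundary covering a compact manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
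We prove that a bounded domain which covers a compact complex manifold is symmetric as soon as its boundary is a continuous graph near one peak point, and is biholomorphic to the ball if this graph is of class $\cC^1$. We also prove that the Teichmüller space of a closed surface of genus at least two has no such realization and is not holomorphically contractible.
\end{abstract}
\maketitle

\section*{Introduction}

In the late 1970s, B.~Wong \cite{Wong} and J.-P.~Rosay \cite{Ros} showed that a bounded domain of $\C^n$ with boundary of class $\cC^2$ which covers a compact complex manifold is biholomorphic to the ball. Here $\Omega$ \emph{covers a compact manifold} if a discrete subgroup of $\Aut(\Omega)$ acts freely on $\Omega$ with compact quotient. In 1989, S.~Frankel \cite{Fr1} proved that a bounded convex domain with this property is symmetric. A.~Zimmer \cite{Zim} later lowered the regularity in the first result to $\cC^{1,1}$, and the recent preprint \cite{OAI} obtains symmetry for semialgebraic domains. Some hypothesis is necessary, since the universal covers of Kodaira surfaces are biholomorphic to non-symmetric bounded domains. The problem is to determine how little boundary regularity forces symmetry. To our knowledge, it was open for boundaries of class $\cC^{1,\alpha}$ with $\alpha<1$, of class $\cC^1$, and for Lipschitz boundaries.

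We show that continuity is enough, and that it is only needed near one point. We say that $\partial\Omega$ is \emph{continuous near} $q\in\partial\Omega$ if, in suitable real affine coordinates, $\Omega$ coincides near $q$ with $\{x_{2n}>\rho(x_1,\dots,x_{2n-1})\}$ for a continuous function $\rho$. We say that $q$ is a \emph{peak point} if there are a neighborhood $U$ of $q$ and a continuous function on $\overline\Omega\cap U$, plurisubharmonic in $\Omega\cap U$, which vanishes at $q$ and is negative elsewhere.

\begin{thm}\label{Cont}
Let $\Omega\subset\C^n$ be a bounded domain which covers a compact manifold, and let $q\in\partial\Omega$ be a peak point. If $\partial\Omega$ is continuous near $q$, then $\Omega$ is a bounded symmetric domain.
\end{thm}

The polydisc shows that one cannot conclude more, even for Lipschitz boundaries. With one derivative we obtain the ball:

\begin{thm}\label{Ball}
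Let $\Omega\subset\C^n$ be a bounded domain which covers a compact manifold, and let $q\in\partial\Omega$ be a peak point. If $\partial\Omega$ is of class $\cC^1$ near $q$, then $\Omega$ is biholomorphic to the unit ball.
\end{thm}

The peak condition cannot be removed: the boundary of the product of a disc with any bounded domain has real analytic pieces. However, every bounded domain has a peak point, for instance a point of $\overline\Omega$ farthest from the origin. We therefore obtain:

\begin{cor}
Let $\Omega\subset\C^n$ be a bounded domain which covers a compact manifold. If $\partial\Omega$ is continuous, in particular if it is Lipschitz, then $\Omega$ is symmetric. If $\partial\Omega$ is of class $\cC^1$, then $\Omega$ is biholomorphic to the unit ball.
\end{cor}

Theorem \ref{Cont} comes from an intrinsic statement. An open subset $V$ of a complex manifold $M$ is \emph{holomorphically contractible in $M$} if the inclusion is joined to a constant map by a continuous path in $\Hol(V,M)$. We call $M$ \emph{holomorphically contractible} if this holds for $V=M$, and \emph{holomorphically contractible on compact sets} if it holds for every $V\Subset M$.

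\begin{thm}\label{Contr}
For a bounded domain $\Omega\subset\C^n$ which covers a compact manifold, the following are equivalent:
\begin{enumerate}
\item $\Omega$ is symmetric;
\item $\Omega$ is holomorphically contractible;
\item $\Omega$ is holomorphically contractible on compact sets.
\end{enumerate}
\end{thm}

In particular, Frankel's theorem remains true with ``star-shaped'' in place of ``convex''. The method also applies to Teichmüller spaces, although their quotients are not compact:

\begin{thm}\label{Teich}
Let $\cT$ be the Teichmüller space of a closed surface of genus at least $2$. Then the identity is an isolated point of $\Hol(\cT,\cT)$, and $\cT$ is not holomorphically contractible, even on compact sets. Moreover, if a bounded domain is biholomorphic to $\cT$, then its boundary is not continuous near any of its peak points.
\end{thm}

V.~Markovic \cite{Mar} proved that $\cT$ is not biholomorphic to a convex domain, and S.~Gupta and H.~Seshadri \cite{GS} excluded domains which are locally strictly convex at a boundary point. Theorem \ref{Teich} contains both statements. It also excludes every star-shaped realization; the case of the Bers embedding was studied by S.~Krushkal in \cite{Kr1}. In genus $2$, the space $\cT$ is biholomorphic to the Teichmüller space of the sphere with six punctures. In this case Theorem \ref{Teich} is therefore incompatible with the assertion of \cite{Kr2} that Teichmüller spaces of punctured spheres are holomorphically contractible.

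Our focus on a single boundary point follows the local study of the Kähler-Einstein metric by S.~Gontard \cite{Gon}, which builds on \cite{CY,Bla}. There, the Kähler-Einstein potential is compared near a strictly pseudoconvex point with Fefferman's approximate solution, and all the derivatives of the difference are controlled through the linear elliptic equation that it satisfies. When the boundary has no regularity, the metric is instead transported to a fixed compact set by biholomorphisms. Our argument has an analogue of each step: we compare the potential with its own pullback by a map close to the identity, such as a small inward translation transported by an automorphism. The difference then has a sign, and the Harnack inequality takes the place of the gradient estimate.

Producing one-parameter groups from translations and rescaling goes back to \cite{Fr1,BP}. Like \cite{Zim}, we rely on the splitting theorem of Frankel and Nadel. The isolation of the identity is classical for hyperbolic Riemann surfaces with non-abelian fundamental group (see \cite{Hei} for plane domains).

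Section 1 fixes notations and states the known results that we need. In Section 2 we estimate the holomorphic maps close to the identity of a Kähler-Einstein manifold, and we show that there are none if the automorphism group is discrete and cocompact. In Section 3 we deduce Theorems \ref{Cont} and \ref{Contr}, then we describe the Kähler-Einstein potential near a $\cC^1$ peak point and prove Theorem \ref{Ball}. Section 4 is devoted to Theorem \ref{Teich}.

\section{Preliminaries and notations}

Manifolds are connected, $\D$ is the unit disc, and spaces of holomorphic maps carry the topology of locally uniform convergence. We sum over repeated indices. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Kähler-Einstein metrics and holomorphic vector fields}
By a \emph{Kähler-Einstein manifold} we mean a complex manifold $M$ of positive dimension with a complete Kähler metric $g$ such that $\mathrm{Ric}(g)=-g$. In local coordinates, the potential $\varphi:=\log\det(g_{i\bar j})$ then satisfies
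\begin{equation}\label{MA}
\varphi_{i\bar j}=g_{i\bar j},\qquad \det(\varphi_{i\bar j})=e^{\varphi}.
\end{equation}
Such a metric exists on every bounded pseudoconvex domain \cite{CY,MY}, and on every covering of a compact manifold with ample canonical bundle \cite{Aub,Yau1}. We identify real tangent vectors with their $(1,0)$ parts, and set $g(Z,W):=g_{i\bar j}Z^i\overline{W^j}$ and $|Z|_g^2:=g(Z,Z)$. We denote the distance by $d$, the volume form by $dV$, and we set $\Delta:=g^{i\bar j}\partial_i\partial_{\bar j}$. The Schwarz lemma for volume forms \cite{Yau2,MY} states that
\begin{equation}\label{Schwarz}
\Phi^*dV\le dV\qquad\text{for every }\Phi\in\Hol(M,M).
\end{equation}
In particular, automorphisms are isometries.

To a holomorphic vector field $X$ we associate the opposite of its divergence, and the real part of this function:
\[
f_X:=-\partial_iX^i-X^i\varphi_i,\qquad h_X:=\re f_X .
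\]
The following facts are classical (compare \cite{Mat}).

\begin{prop}\label{Div}
Let $X$ be a holomorphic vector field on a Kähler-Einstein manifold $M$.
\begin{enumerate}
\item We have $\partial_{\bar j}f_X=-g_{i\bar j}X^i$, $\nabla_{\bar k}\nabla_{\bar j}f_X=0$ and $\Delta f_X=f_X$.
\item If $h_X\ge0$, then either $h_X>0$ on $M$, or $h_X\equiv0$. In the second case $X$ generates a one-parameter group of automorphisms.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{Div}]
The first formula follows from \eqref{MA}, and the other two follow by covariant differentiation. Hence $\Delta h_X=h_X$, and the alternative is the strong maximum principle. If $h_X\equiv0$, the local flow of $X$ preserves $dV$, hence it preserves $g$ by \eqref{MA}. Finally, a Killing field on a complete manifold is complete.
\end{proof}

\subsection{Domains covering a compact manifold}
Let $\Omega$ be a bounded domain which covers a compact manifold $N$. The Bergman metric shows that the canonical bundle of $N$ is ample, so $\Omega$ is a Kähler-Einstein manifold. The Kobayashi distance of $\Omega$ is an invariant length distance with compact quotient, so it is complete. Hence $\Omega$ is taut (see \cite{Kob}), and so are its closed submanifolds. We use tautness of a manifold $M$ in the following form: a sequence of holomorphic maps into $M$, defined on domains which exhaust a manifold, has a locally uniformly convergent subsequence if the images of one point stay in a compact set.

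We need the following theorem of S.~Frankel \cite[Theorem 0.1]{Fr2}, which completes work of A.~Nadel \cite{Nad}.

\begin{prop}[Frankel, Nadel]\label{FN}
Let $N$ be a compact complex manifold with ample canonical bundle. Then a finite unramified cover of $N$ is biholomorphic to $N_1\times N_2$, where the universal cover of $N_1$ is a bounded symmetric domain and the universal cover of $N_2$ has a discrete automorphism group. Either factor may be a point.
\end{prop}

\subsection{Peak points}
For $\zeta\in\partial\D$, let $S(\zeta)$ be the interior of the convex hull of $\{\zeta\}\cup\{|t|\le1/2\}$.

\begin{prop}\label{Peak}
Let $q$ be a peak point of a bounded domain $\Omega\subset\C^n$.
\begin{enumerate}
\item If $\gamma_j\in\Aut(\Omega)$ and $\gamma_j(x_j)\to q$, where the points $x_j$ stay in a compact subset of $\Omega$, then $\gamma_j\to q$ locally uniformly.
\item If $\sigma_j\in\Hol(\D,\Omega)$ and $\sigma_j(0)\to q$, then the functions $\zeta\mapsto\sup_{S(\zeta)}|\sigma_j-q|$ tend to $0$ in $L^2(\partial\D)$.
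\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{Peak}]
Take the maximum of the local peak function and of a negative constant close to $0$, and extend it by this constant. This gives a continuous function $\psi$ on $\overline\Omega$, plurisubharmonic in $\Omega$, with $\psi(q)=0$ and $\psi<0$ elsewhere. If $\gamma:\Omega\to\overline\Omega$ is a limit of a subsequence of $(\gamma_j)$, then $\psi\circ\gamma$ is plurisubharmonic and attains its maximum $0$. Hence $\gamma\equiv q$, which proves (1).

For every $\epsilon>0$ there is $C$ such that $|z-q|^2\le\epsilon-C\psi(z)$ on $\overline\Omega$. By the submean inequality, $\|\sigma_j-q\|_{H^2}^2\le\epsilon-C\psi(\sigma_j(0))$. Thus $\sigma_j\to q$ in the Hardy space $H^2$, and (2) follows from the Hardy-Littlewood maximal theorem.
\end{proof}

\section{Holomorphic maps close to the identity}

Let $M$ be a Kähler-Einstein manifold, let $o\in M$, and let $B$ be a closed metric ball of positive radius centered at $o$. For a compact set $K$, a map $\Phi$ and a vector field $X$, we set
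\[
\|\Phi\|_K:=\sup_{x\in K}d(x,\Phi(x)),\qquad \|X\|_K:=\sup_K|X|_g .
\]
The next estimate is the basis of the paper. The point is that it is linear in $\|\Phi\|_B$.

\begin{prop}\label{Est}
For every compact set $K\subset M$, there exist a constant $C_K$ and a neighborhood of $\id$ in $\Hol(M,M)$ on which $\|\Phi\|_K\le C_K\|\Phi\|_B$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{Est}]
Choose domains $V\Subset V'\Subset M$ with $K\cup B\subset V$. If $\Phi$ is close to the identity, then by the Cauchy estimates $\Phi^*g$ is a metric on $\overline{V'}$, as close to $g$ in the $\cC^3$ norm as we wish. Set
\[
u:=\log\frac{dV}{\Phi^*dV}.
\]
By \eqref{Schwarz}, $u\ge0$. In local coordinates the potential of $\Phi^*g$ is $\varphi-u$, so both $\varphi$ and $\varphi-u$ solve the Monge-Ampère equation in \eqref{MA}. We subtract the logarithms of the two equations and obtain, on $V'$,
\begin{equation}\label{Lin}
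a^{i\bar j}u_{i\bar j}=u,\qquad (a^{i\bar j}):=\int_0^1\big((1-s)g+s\,\Phi^*g\big)^{-1}ds .
\end{equation}
The ellipticity constants and the $\cC^3$ norms of the coefficients are bounded independently of $\Phi$. The Harnack inequality and the interior Schauder estimates \cite{GT} give $\|u\|_{\cC^3(\overline V)}\le Cu(o)$. In a chart at $o$ we have $u(o)=\varphi(o)-\varphi(\Phi(o))-\log|\det d\Phi(o)|^2$. The Cauchy estimates therefore give
\begin{equation}\label{uEst}
\|u\|_{\cC^3(\overline V)}\le C\|\Phi\|_B .
\end{equation}

Consider a coordinate ball contained in $V$ and relatively compact in its chart. If $\Phi$ is close to the identity, it maps this ball into the chart, and
\[
g_{k\bar l}(\Phi)\,\partial_i\Phi^k\,\overline{\partial_j\Phi^l}=g_{i\bar j}-u_{i\bar j}.
\]
We apply $\partial_m$:
\[
g_{k\bar l}(\Phi)\,\partial_m\partial_i\Phi^k\,\overline{\partial_j\Phi^l}
=\partial_mg_{i\bar j}-(\partial_rg_{k\bar l})(\Phi)\,\partial_m\Phi^r\,\partial_i\Phi^k\,\overline{\partial_j\Phi^l}-u_{i\bar jm}.
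\]
The first two terms on the right cancel at any point where $\Phi$ has the $1$-jet of the identity. By \eqref{uEst}, the holomorphic map $E:=\Phi-\id$ thus satisfies
\[
|\partial^2E|\le C\big(|E|+|\partial E|+\|\Phi\|_B\big).
\]
By Gronwall's lemma along segments, a bound $|E|+|\partial E|\le C\|\Phi\|_B$ at one point of the coordinate ball extends to the whole ball, with a larger constant. This bound holds at $o$, and the quantities $|E|+|\partial E|$ computed in two charts are comparable. We conclude by covering $K\cup\{o\}$ with finitely many such balls whose union is connected.
\end{proof}

\begin{defn}
We denote by $\cK(M)$ the closure, for locally uniform convergence, of the set of holomorphic vector fields of the form
\begin{equation}\label{Tang}
X=\lim_{j\to\infty}\frac{\Phi_j-\id}{\epsilon_j},\qquad \Phi_j\in\Hol(M,M),\quad \Phi_j\to\id,\quad \epsilon_j\to0^+,
\end{equation}
where the limit is locally uniform in every chart. We set $\cK_1(M):=\{X\in\cK(M):\|X\|_B=1\}$.
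\end{defn}

\begin{prop}\label{Cone}
\begin{enumerate}
\item The set $\cK(M)$ is invariant under $\Aut(M)$ and under multiplication by positive numbers, and $\cK_1(M)$ is compact.
\item Every $X\in\cK(M)$ satisfies $h_X\ge0$.
\item If $\id$ is not isolated in $\Hol(M,M)$, then $\cK_1(M)\ne\emptyset$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{Cone}]
The invariance is clear. Proposition \ref{Est} gives $\|X\|_K\le C_K\|X\|_B$ on $\cK(M)$, so compactness follows from Montel's theorem. For $X$ as in \eqref{Tang}, we have $2h_X=\lim\epsilon_j^{-1}\log(dV/\Phi_j^*dV)\ge0$, and this inequality passes to the closure. Finally, let $\Phi_j\to\id$ with $\Phi_j\ne\id$. Then $\epsilon_j:=\|\Phi_j\|_B$ is positive by the identity theorem. By Proposition \ref{Est} and Montel's theorem, the limit \eqref{Tang} exists along a subsequence, and it satisfies $\|X\|_B=1$.
\end{proof}

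\begin{prop}\label{Isol}
If $\Aut(M)$ is discrete and $M/\Aut(M)$ is compact, then $\id$ is isolated in $\Hol(M,M)$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{Isol}]
Take $B$ so large that its images under $\Aut(M)$ cover $M$. If $\id$ is not isolated, then $\cK_1(M)$ is compact and non-empty. Since $\Aut(M)$ is discrete, Propositions \ref{Div} and \ref{Cone} give $h_X>0$ for every $X\in\cK_1(M)$. The continuous function
\[
(X,x)\longmapsto\frac{\im f_X(x)}{h_X(x)}
\]
attains its maximum $\mu$ over $\cK_1(M)\times B$ at some point $(X_0,x_0)$. This function is unchanged when $X$ is multiplied by a positive number, and when an automorphism acts simultaneously on $X$ and $x$. Hence it is at most $\mu$ on all of $\cK_1(M)\times M$.

The holomorphic vector field $Z:=(\mu+i)X_0$ is not zero, and
\[
h_Z=\mu\, h_{X_0}-\im f_{X_0}\ge0\quad\text{on }M,\qquad h_Z(x_0)=0 .
\]
By Proposition \ref{Div}, $Z$ generates a one-parameter group of automorphisms. This contradicts discreteness.
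\end{proof}

\begin{prop}\label{NotIsol}
If $M$ is taut and holomorphically contractible on compact sets, then $\id$ is not isolated in $\Hol(M,M)$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{NotIsol}]
Let $V_j\Subset M$ be domains which contain $B$ and exhaust $M$. Let $(H_j^t)_{0\le t\le1}$ be a path in $\Hol(V_j,M)$ from the inclusion to a constant. The function $t\mapsto\|H_j^t\|_B$ is continuous, vanishes at $0$, and is at least $\frac12\operatorname{diam}B$ at $1$. Given $0<\eta<\frac12\operatorname{diam}B$, choose $t_j$ with $\|H_j^{t_j}\|_B=\eta$. By tautness, a subsequence of $(H_j^{t_j})$ converges to some $\Phi_\eta\in\Hol(M,M)$ with $\|\Phi_\eta\|_B=\eta$. By tautness and the identity theorem, $\Phi_\eta\to\id$ as $\eta\to0$.
\end{proof}

\section{Local boundary rigidity}

\subsection{Proof of Theorems \ref{Cont} and \ref{Contr}}

\begin{prop}\label{Loc}
Let $\Omega\subset\C^n$ be a bounded domain whose boundary is continuous near $q$. If a sequence $\gamma_j\in\Aut(\Omega)$ converges locally uniformly to $q$, then $\Omega$ is holomorphically contractible on compact sets.
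\end{prop}

\begin{proof}[Proof of Proposition \ref{Loc}]
Let $v\in\C^n$ be the vector $\partial/\partial x_{2n}$ of the coordinates in which $\partial\Omega$ is a graph. There exist $t_0>0$ and a Euclidean ball $U$ centered at $q$ such that
\begin{equation}\label{Seg}
(\Omega\cap U)+tv\subset\Omega\quad\text{for }0\le t\le t_0,\qquad U+t_0v\subset\Omega .
\end{equation}
Translating by $tv$, and then contracting the ball $U+t_0v$ linearly to its center, we see that $\Omega\cap U$ is holomorphically contractible in $\Omega$. Let $(H^t)$ be this path. If $V\Subset\Omega$, then $\gamma_j(V)\subset\Omega\cap U$ for large $j$, and $\gamma_j^{-1}\circ H^t\circ\gamma_j$ contracts $V$ in $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Contr}]
The Harish-Chandra realization of a bounded symmetric domain is convex, so (1) implies (2). Clearly (2) implies (3).

Assume (3). Then $\Omega$ is simply connected. By Proposition \ref{FN}, it is biholomorphic to $D\times Y$, where $D$ is symmetric and $Y$ is the universal cover of $N_2$. Suppose that $Y$ is not a point. The canonical bundle of $N_2$ is ample, so $Y$ is a Kähler-Einstein manifold. Its automorphism group is discrete and cocompact. As a closed submanifold of $\Omega$, it is taut. It is also holomorphically contractible on compact sets: for $V\Subset Y$, restrict a contraction in $\Omega$ to a slice $\{x\}\times V$ and project it to $Y$. Propositions \ref{Isol} and \ref{NotIsol} now contradict each other. Hence $Y$ is a point.
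\end{proof}

\begin{proof}[Proof of Theorem \ref{Cont}]
Since the quotient is compact, a sequence of $\Omega$ which tends to $q$ can be written $\gamma_j(x_j)$, with $\gamma_j\in\Aut(\Omega)$ and $x_j$ in a compact set. We apply Proposition \ref{Peak}, Proposition \ref{Loc} and Theorem \ref{Contr}.
\end{proof}

\subsection{The Kähler-Einstein potential near a $\cC^1$ peak point}
In this subsection $\Omega$ and $q$ satisfy the hypotheses of Theorem \ref{Ball}. By Theorem \ref{Cont}, $\Omega$ is symmetric, hence homogeneous. We take for $B$ the closed ball of radius $1$ centered at $o$. We denote by $\delta$ the Euclidean distance to $\partial\Omega$ and by $\nu$ the inner unit normal at $q$. We regard $\nu$ as a constant vector field and set
\[
h:=h_\nu=-\re(\nu^i\varphi_i).
\]

\begin{prop}\label{Lim}
Let $\gamma_j\in\Aut(\Omega)$ converge to $q$, and set $N_j:=\|\gamma_j^*\nu\|_B$. Then a subsequence of $\gamma_j^*\nu/N_j$ converges locally uniformly to some $X\in\cK_1(\Omega)$. Moreover, $f_X$ is real and positive.
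\end{prop}

\begin{proof}[Proof of Proposition \ref{Lim}]
Let $|\theta|<\pi/2$ and $v:=e^{i\theta}\nu$. Since $\partial\Omega$ is of class $\cC^1$ near $q$, condition \eqref{Seg} holds for some $U$ and $t_0$. The flow of $X_j:=\gamma_j^*v$ is
\[
\Phi_j^t:=\gamma_j^{-1}\circ(\gamma_j+tv),\qquad 0\le t\le t_0 .
\]
It is defined on any given compact set for large $j$. The point $\Phi_j^{t_0}(o)$ leaves every compact subset of $\Omega$, because its image under $\gamma_j$ tends to $q+t_0v\ne q$.

Fix domains $B\subset V\Subset V'\Subset\Omega$. The constants below depend on $V$ and $V'$, but not on $j$ or $\eta$. For small $\eta>0$ and large $j$, there is a first time $t_j>0$ at which $\sup_{V'}|\Phi_j^{t_j}-\id|=\eta$. By tautness, a subsequence of $(\Phi_j^{t_j})$ converges to some $\Phi_\eta\in\Hol(\Omega,\Omega)$ with $\sup_{V'}|\Phi_\eta-\id|=\eta$. By Vitali's theorem, such maps tend to $\id$ as $\eta\to0$. Proposition \ref{Est} therefore gives $\|\Phi_\eta\|_B\ge c\eta$ for small $\eta$.

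Since $X_j$ is invariant under its own flow, we have
\[
\Phi_j^{t_j}-\id=\Big(\int_0^{t_j}d\Phi_j^t\,dt\Big)X_j .
\]
The Cauchy estimates give $|d\Phi_j^t-I|\le C\eta$ on $V$ for $t\le t_j$. Hence, for small $\eta$ and for large $j$ in the subsequence,
\begin{equation}\label{Flow}
\sup_V|\Phi_j^{t_j}-\id-t_jX_j|\le C\eta^2,\qquad c\eta\le t_jN_j\le C\eta .
\end{equation}
Fixing $\eta$, we see that $X_j/N_j$ is bounded on $V$ along a subsequence. We let $V$ exhaust $\Omega$ and use a diagonal argument. This gives a subsequence along which $\gamma_j^*\nu/N_j$ converges to a holomorphic vector field $X$ with $\|X\|_B=1$.

We now apply \eqref{Flow} within this subsequence, for any $\theta$ and any small $\eta$. We obtain numbers $\epsilon_\eta\in[c\eta,C\eta]$ such that $(\Phi_\eta-\id)/\epsilon_\eta\to e^{i\theta}X$ on $V$ as $\eta\to0$. By Proposition \ref{Est} and Vitali's theorem, the convergence is locally uniform on $\Omega$. Thus $e^{i\theta}X\in\cK(\Omega)$, and $\re(e^{i\theta}f_X)\ge0$ for every $|\theta|<\pi/2$. So $f_X$ is real and non-negative. Since $X\ne0$, Proposition \ref{Div} shows that $f_X\not\equiv0$, and then that $f_X>0$.
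\end{proof}

We equip $\D$ with the Poincaré metric of curvature $-1$. For $a>0$, an \emph{$a$-disc} is a totally geodesic holomorphic embedding $\sigma:\D\to\Omega$ which multiplies lengths by $a$. Dots denote derivatives along the image under $\sigma$ of a unit speed geodesic of $\D$.

\begin{prop}\label{Asy}
Let $a,\epsilon>0$. There exist $c>0$ and a neighborhood $U$ of $q$ such that the following hold at every point of $\Omega\cap U$, along every geodesic of every $a$-disc through this point:
\begin{equation}\label{AsyEq}
h\ge\frac c\delta,\qquad \big|\dot h+2\re g(\nu,\dot\sigma)\big|\le\frac\epsilon2h,\qquad \ddot h\ge|\dot h|-\frac\epsilon2h .
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{Asy}]
Consider points $z_j\to q$, and geodesics of $a$-discs through these points. It suffices to prove that \eqref{AsyEq} holds along a subsequence, with some $c>0$. Write $z_j=\gamma_j(o)$ with $\gamma_j\in\Aut(\Omega)$. By Propositions \ref{Peak} and \ref{Lim}, we may assume that $\gamma_j^*\nu/N_j\to X$. Then $h\circ\gamma_j/N_j\to h_X=f_X>0$, locally uniformly with all derivatives. We may also assume that the images under $\gamma_j^{-1}$ of the discs and of the geodesics converge.

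The segment $t\mapsto z_j-t\nu$ reaches $\partial\Omega$ before the time $2\delta(z_j)$. Before that, it leaves the compact ball $\gamma_j(B)$, in which its speed is at most $N_j$. Hence $2\delta(z_j)N_j\ge1$, which gives the first inequality.

Since $f_X$ is real, Proposition \ref{Div} gives $\dot h_X=-2\re g(X,\dot\sigma)$, whence the second inequality. It also shows that the Hessian of $h_X$ is of type $(1,1)$. On an $a$-disc, the Hessian of $h_X\circ\sigma$ is therefore the product of the Poincaré metric by a function $\lambda$. The Ricci identity in curvature $-1$ gives $d\lambda=d(h_X\circ\sigma)$. Along a geodesic with arc length $s$, it follows that $h_X=A_0+A_+e^s+A_-e^{-s}$. As $h_X>0$, we have $A_\pm\ge0$, so $\ddot h_X\ge|\dot h_X|$. This gives the third inequality.
\end{proof}

\subsection{Proof of Theorem \ref{Ball}}
We use two classical results. The polydisc theorem \cite[Chapter 5]{Mok} says that every tangent vector of a bounded symmetric domain of rank $r$ is tangent to a totally geodesic holomorphically embedded polydisc $\D^r$, on which the metric is a product of multiples of the Poincaré metric. The theorems of Plessner and Luzin-Privalov \cite[Chapter 8]{CL} imply that a meromorphic function on $\D$ vanishes identically if it tends to $0$ at $\zeta$ within $S(\zeta)$, for all $\zeta$ in a set of positive measure.

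\begin{proof}[Proof of Theorem \ref{Ball}]
The ball is the only bounded symmetric domain of rank one. We assume that $\Omega$ has rank $r\ge2$ and derive a contradiction.

\smallskip
\noindent$\bullet$ \emph{Choice of a disc.}
Let $\gamma_j$ and $X$ be as in Proposition \ref{Lim}, and choose $x_0$ with $X(x_0)\ne0$. Let $\iota:\D^r\to\Omega$ be a totally geodesic polydisc with $\iota(0)=x_0$, tangent to $X(x_0)$. After rotating its coordinates, we may assume that the components of $X(x_0)$ are real and non-positive. The diagonal $\sigma_0(t):=\iota(t,\dots,t)$ is an $a$-disc for some $a$, and
\[
dh_X(\sigma_0'(0))=-2\re g(X,\sigma_0'(0))>0 .
\]
Hence there are an open arc $I\subset\partial\D$ and $\epsilon\in(0,1/2)$ such that, for large $j$, the disc $\sigma:=\gamma_j\circ\sigma_0$ satisfies $\dot h>\epsilon h$ at the origin along every radius which ends in $I$. Let $U$ be given by Proposition \ref{Asy}. We take it relatively compact in the region where $\partial\Omega$ is of class $\cC^1$, and so small that the normals near $U$ are close to $\nu$. By Proposition \ref{Peak}, we can fix $j$ so large that
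\[
E:=\{\zeta\in I:\sigma(S(\zeta))\subset U\}
\]
has positive measure.

Along a radius ending in $I$, and as long as $\sigma$ stays in $U$, the function $\beta:=\dot h/h$ satisfies $\dot\beta\ge|\beta|-\beta^2-\epsilon/2$. The right-hand side is positive when $\beta=\epsilon$, so the inequality $\beta>\epsilon$ persists. Let $\zeta\in E$, and let $t\in S(\zeta)$ be close to $\zeta$. The segment $[0,t]$ lies in $S(\zeta)$ and points towards $I$. Hence $\dot h>\epsilon h$ at $t$, and \eqref{AsyEq} gives $|g(\nu,\dot\sigma)|\ge\epsilon h/4\ge c/\delta$.

Define a linear form on $\C^n$ by
\[
\alpha_t(Z):=\frac{g(Z,\sigma'(t))}{|\sigma'(t)|_g^2}.
\]
Since $|\sigma'(t)|_g=2a/(1-|t|^2)$, we have proved that
\begin{equation}\label{Low}
|\alpha_t(\nu)|\ge c\,\frac{1-|t|^2}{\delta(\sigma(t))}\qquad\text{for }\zeta\in E\text{ and }t\in S(\zeta)\text{ close to }\zeta .
\end{equation}

\smallskip
\noindent$\bullet$ \emph{Two holomorphic families of linear forms.}
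The polydisc $\gamma_j\circ\iota$ is totally geodesic. The orthogonal projection onto its tangent bundle is therefore parallel along it, hence holomorphic. Let $\xi_t^1,\dots,\xi_t^r$ be the coordinates of this projection at $\sigma(t)$. These linear forms on $\C^n$ are independent and depend holomorphically on $t$. The form $\alpha_t$ is a combination of them with constant positive coefficients. Since $r\ge2$, the forms $\alpha_t$ and $\xi_t:=\xi^1_t$ are linearly independent. Moreover,
\begin{equation}\label{Up}
|\alpha_t(Z)|+|\xi_t(Z)|\le C(1-|t|^2)\,|Z|_g .
\end{equation}

\smallskip
\noindent$\bullet$ \emph{Conclusion.}
By homogeneity, $|\cdot|_g$ is bounded by a multiple of the Kobayashi metric. In particular $|\nu|_g\le C/\delta$. For $z\in\Omega\cap U$, let $H_z$ be the complex tangent hyperplane at a boundary point nearest to $z$. Since $\partial\Omega$ is of class $\cC^1$, the domain $\Omega$ contains a ball of $z+H_z$ centered at $z$ whose radius $R(z)$ satisfies $R(z)/\delta(z)\to\infty$ as $\delta(z)\to0$. Hence $|Z|_g=o(1/\delta(z))$, uniformly for Euclidean unit vectors $Z\in H_z$.

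Consider the meromorphic map from $\D$ to $(\C^n)^*$ given by
\[
\Theta_t:=\frac{\alpha_t(\nu)\,\xi_t-\xi_t(\nu)\,\alpha_t}{\alpha_t(\nu)^2}.
\]
Let $t\to\zeta\in E$ within $S(\zeta)$. Then $\delta(\sigma(t))\to0$, because $\sigma$ is proper. By \eqref{Low} and \eqref{Up}, the ratio $\xi_t(\nu)/\alpha_t(\nu)$ is bounded, and the restrictions of $\alpha_t/\alpha_t(\nu)$ and $\xi_t/\alpha_t(\nu)$ to $H_{\sigma(t)}$ tend to $0$. So the restriction of $\Theta_t$ to $H_{\sigma(t)}$ tends to $0$. Also $\Theta_t(\nu)=0$, and $\nu$ is uniformly transverse to $H_{\sigma(t)}$. Thus $\Theta_t\to0$.

Since $E$ has positive measure, $\Theta\equiv0$. This contradicts the independence of $\alpha_t$ and $\xi_t$.
\end{proof}

\section{Proof of Theorem \ref{Teich}}

The space $\cT$ is biholomorphic to a bounded pseudoconvex domain, so it is a Kähler-Einstein manifold and Proposition \ref{Cone} applies. Proposition \ref{Isol} does not, since the quotient of $\cT$ by the mapping class group $\Mod$ is not compact. We replace it with an argument along Teichmüller discs.

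We first recall what we need from Teichmüller theory. Let $n:=\dim_\C\cT$ and $o\in\cT$. Let $\MF$ be the space of non-zero measured foliations and $\PMF$ its compact projectivization. Two foliations $F,G$ \emph{fill} if $i(F,\cdot)+i(G,\cdot)>0$ on $\MF$, where $i$ is the intersection number. The Thurston measure $m$ on $\MF$ is invariant under $\Mod$, has full support, is finite on bounded sets, and satisfies $m(sA)=s^{2n}m(A)$.

\begin{enumerate}
\item[(T1)] The Kobayashi distance of $\cT$ is the Teichmüller distance $d_\cT$, which is complete. The group $\Aut(\cT)$ is the image of $\Mod$, which acts properly discontinuously \cite{Roy}.
\item[(T2)] For $F\in\MF$ and $x\in\cT$, there is a unique holomorphic quadratic differential $Q_F(x)$ on $x$ with horizontal foliation $F$. It depends continuously on $(F,x)$ \cite{HM}. Let $G_F(x)$ be its vertical foliation. The extremal lengths of $F$ and of $G_F(x)$ at $x$ are both equal to the area of $Q_F(x)$. The map $(F,x)\mapsto(F,G_F(x))$ is a homeomorphism onto the open set of pairs which fill \cite{GM}. We denote its inverse by $(F,G)\mapsto(F,x(F,G))$.
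\item[(T3)] We have $e^{2d_\cT(x,x')}=\max_F\Ext_F(x)/\Ext_F(x')$ \cite{Ker} and $i(F,G)^2\le\Ext_F\Ext_G$ \cite{Min}. The function $\Ext_F$ is of class $\cC^1$, and $\partial\Ext_F=Q_F$ as a cotangent vector \cite{Gar}.
\item[(T4)] If $F$ has only three-pronged singularities and no saddle connection, then every $Q_F(x)$ has simple zeros, and $\Ext_F$ is smooth and strictly plurisubharmonic on $\cT$. See the formula for the Levi form in \cite{Miy}.
\item[(T5)] The Masur-Veech measure on differentials of area one is the measure induced by $m\times m$ (see \cite{ABEM}). It is $\mathrm{SL}_2(\mathbb R)$-invariant. Modulo $\Mod$, it is finite and ergodic for the geodesic flow \cite{Mas,Vee}. The number of $\gamma\in\Mod$ with $d_\cT(o,\gamma o)\le R$ is asymptotic to a positive multiple of $e^{2nR}$ \cite{ABEM}.
\item[(T6)] Every orbit of $\Mod$ in $\PMF$ is dense \cite{FLP}. The iterates of a pseudo-Anosov element converge to its attracting fixed point, uniformly on the compact subsets of $\PMF$ which avoid its repelling fixed point \cite{Iva}.
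\end{enumerate}

Set $y_F:=1/\Ext_F$. Let $x\in\cT$, and let $\xi_1+i\xi_2$ be the natural coordinates of $Q_F(x)$, so that $F=|d\xi_2|$. For $\re w>0$, the charts $\zeta_w:=y_F(x)\xi_1+iw\xi_2$ define a point $\sigma(w)\in\cT$. The map $\sigma$ is a Teichmüller disc, which we call the \emph{$F$-disc} through $x=\sigma(y_F(x))$. It depends continuously on $(F,x)$. Replacing $x$ with another point of the disc changes the parameter by an imaginary translation. We have $Q_F(\sigma(w))=d\zeta_w^2/(\re w)^2$, hence
\begin{equation}\label{Disc}
y_F(\sigma(w))=\re w,\qquad \partial y_F(\sigma(w))=-d\zeta_w^2,\qquad G_F(\sigma(w))=\frac{G_F(\sigma(1+i\im w))}{\re w}.
\end{equation}
In particular, $\partial y_F$ is a holomorphic section of the cotangent bundle along each $F$-disc.

For a holomorphic vector field $X$ on $\cT$, we set
\[
p=p_{F,X}:=\partial y_F(X).
\]
This function is holomorphic on each $F$-disc, and we denote by $p'$ its derivative with respect to $w$. Both $p$ and $p'$ are continuous in $(F,X,x)$, the latter by the Cauchy formula. For $\kappa>0$, we set
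\[
A_\kappa(F,X):=\{x\in\cT:\ y_F(x)\,|p'(x)|>\kappa\,|p(x)|\}.
\]
This set is equivariant under $\Mod$. It does not change when $F$ or $X$ is multiplied by a positive number.

\begin{lem}\label{Fatou}
Let $X\in\cK(\cT)$ and $\kappa>0$. For almost every $F$, the following holds for almost every $G$ which fills with $F$: we have $x(F,sG)\notin A_\kappa(F,X)$ for all large $s$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{Fatou}]
Let $\sigma$ be an $F$-disc, and let $x=\sigma(w)$ and $x'=\sigma(w+t)$ with $t>0$. For $\Phi\in\Hol(\cT,\cT)$, facts (T1) and (T3) give
\[
\frac{y_F(\Phi(x'))}{y_F(\Phi(x))}\le e^{2d_\cT(x,x')}=\frac{y_F(x')}{y_F(x)}.
\]
We pass to the limit in \eqref{Tang}, and then to the closure. We find that $\re p/\re w$ is non-increasing along horizontal half-lines. Hence $\re p$ is bounded below on each rectangle $\{0<\re w<1,\ |\im w|<L\}$. By the theorems of Fatou and Luzin-Privalov, either $p\circ\sigma\equiv0$, or $p\circ\sigma$ has a finite non-zero angular limit at almost every point $ib$ of the imaginary axis. At such a point, the Cauchy estimates give $(\re w)\,p'\to0$ along the horizontal half-line. In both cases, for almost every $b$, we have $\sigma(1/s+ib)\notin A_\kappa(F,X)$ for all large $s$.

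The differentials $d\zeta_{1+ib}^2$, $b\in\mathbb R$, form an orbit of the horocycle flow. By \eqref{Disc}, the required property thus holds at almost every point of every such orbit. This flow preserves the Masur-Veech measure, and the property is invariant under scaling of $F$ and $G$. We conclude by (T5) and Fubini's theorem.
\end{proof}

\begin{lem}\label{Leaf}
If $\cK_1(\cT)\ne\emptyset$, then there exist $F\in\MF$ and $X\in\cK_1(\cT)$ such that $p'_{F,X}\equiv0$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{Leaf}]
Suppose that no such pair exists. For an open ball $V\subset\cT$ centered at $o$ and $\kappa>0$, the quantity $m\big(G_F(V\cap A_\kappa(F,X))\big)$ is lower semicontinuous in $(F,X)$, because the condition which defines this set is open in $(F,X,G)$. It increases when $V$ grows and $\kappa$ decreases, and for each pair it is eventually positive. By compactness of $\PMF\times\cK_1(\cT)$, there exist $V$ and $\kappa$ such that
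\begin{equation}\label{Unif}
m\big(G_F(V\cap A_\kappa(F,X))\big)>\kappa\qquad\text{whenever }\Ext_F(o)=1\text{ and }X\in\cK_1(\cT).
\end{equation}

Fix $X\in\cK_1(\cT)$. Choose $F_1,F_2$ which fill and for which the conclusion of Lemma \ref{Fatou} holds. For $x\in\cT$, fact (T3) gives $G$ with $\Ext_G(o)=1$ and $\Ext_G(x)=e^{-2d_\cT(o,x)}$. By compactness $i(F_1,G)+i(F_2,G)\ge c$, so (T3) gives
\[
\max_{k=1,2}\Ext_{F_k}(x)\ge c\,e^{2d_\cT(o,x)}.
\]
By (T5), for large $R$ there are at least $ce^{2nR}$ elements $\gamma$ with $R-1<d_\cT(o,\gamma o)\le R$. Hence, for $F=F_1$ or $F=F_2$ and for a sequence $R\to\infty$, the set
\[
\Gamma_R:=\{\gamma\in\Mod:\ d_\cT(o,\gamma o)\le R,\ \Ext_F(\gamma o)\ge c\,e^{2R}\}
\]
has at least $ce^{2nR}$ elements.

For $\gamma\in\Gamma_R$, set $E_\gamma:=G_F(\gamma V\cap A_\kappa(F,X))$ and $\lambda:=\Ext_F(\gamma o)^{1/2}$. We apply \eqref{Unif} to $\gamma^{-1}F/\lambda$ and to the normalization of $\gamma^*X$. We obtain $m(E_\gamma)\ge\kappa\lambda^{2n}\ge ce^{2nR}$. The sets $\gamma V$ have bounded overlap and $G_F$ is injective, so
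\[
m\Big(\bigcup_{\gamma\in\Gamma_R}E_\gamma\Big)\ge c\,e^{4nR}.
\]
On the other hand, if $x\in\gamma V$ and $G=G_F(x)$, then $\Ext_G(x)=\Ext_F(x)$. Hence
\[
\Ext_G(o)\le e^{4d_\cT(o,x)}\Ext_F(o)\le Ce^{4R}.
\]
We rescale by $e^{-2R}$ and obtain, for a sequence $R\to\infty$,
\[
m\big\{G:\ F,G\text{ fill},\ \Ext_G(o)\le C,\ x(F,e^{2R}G)\in A_\kappa(F,X)\big\}\ge c .
\]
By Lemma \ref{Fatou} and dominated convergence, the left-hand side tends to $0$. This is a contradiction.
\end{proof}

\begin{lem}\label{Const}
If $\cK_1(\cT)\ne\emptyset$, then for every $F\in\MF$ there exists $X\in\cK_1(\cT)$ such that $p_{F,X}$ is constant on $\cT$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{Const}]
The pairs $([F],X)$ for which $p_{F,X}$ is constant form a compact subset of $\PMF\times\cK_1(\cT)$. Its projection to $\PMF$ is closed and invariant under $\Mod$. By (T6), it suffices to find one such pair.

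Let $(F,X)$ be given by Lemma \ref{Leaf}. By \eqref{Disc}, we have $p(x)=P([G_F(x)])$, where $P$ is a continuous function on the open set of classes which fill with $F$. We may assume that $P\not\equiv0$. By (T6), there is a pseudo-Anosov element $\gamma$ whose attracting fixed point $[G_+]$ lies in the open set $\{P\ne0\}$. Let $[G_-]$ be its repelling fixed point. Since $[F]\ne[G_+]$, we have $\gamma^{-k}[F]\to[G_-]$. For each $x\in\cT$, the classes $[G_{\gamma^{-k}F}(x)]$ thus converge to $[G_{G_-}(x)]\ne[G_-]$. By (T6) again,
\[
[G_F(\gamma^kx)]=\gamma^k[G_{\gamma^{-k}F}(x)]\longrightarrow[G_+].
\]
Hence $p\circ\gamma^k$ converges pointwise to the non-zero constant $P([G_+])$.

After normalization, a subsequence of the pairs $(\gamma^{-k}F,(\gamma^k)^*X)$ converges to some $(F',X')$ with $X'\in\cK_1(\cT)$. The function $p_{F',X'}$ is then a pointwise limit of positive multiples of $p\circ\gamma^k$, so it is constant.
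\end{proof}

\begin{proof}[Proof of Theorem \ref{Teich}]
Assume that $\id$ is not isolated in $\Hol(\cT,\cT)$. Then $\cK_1(\cT)\ne\emptyset$ by Proposition \ref{Cone}. Choose $F$ as in (T4), for instance the horizontal foliation of a generic rotation of a differential with simple zeros. Write $y:=y_F$. By Lemma \ref{Const}, there is a holomorphic vector field $X\ne0$ such that $p=X^i\partial_iy$ is constant. Applying $\partial_{\bar j}$, we see that $X$ lies in the kernel of the Hermitian form
\[
y_{i\bar j}=-y^2(\Ext_F)_{i\bar j}+2y^3(\Ext_F)_i(\Ext_F)_{\bar j}.
\]
By (T4), this is the sum of a negative definite form and a form of rank one. Its kernel thus has dimension at most one. The kernel contains the tangent vector $\sigma'$ of the $F$-disc, because $\partial y$ is holomorphic along this disc. Since $\partial y(\sigma')=1/2$, we get $X=2p\,\sigma'$ along every $F$-disc, and $p\ne0$.

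The integral curves of the holomorphic vector field $iX/(2p)$ are then the curves $b\mapsto\sigma(w+ib)$, which are defined for all $b\in\mathbb R$. This field generates a non-trivial one-parameter group of automorphisms, which contradicts (T1). Hence $\id$ is isolated. Since $\cT$ is taut by (T1), Proposition \ref{NotIsol} shows that $\cT$ is not holomorphically contractible on compact sets.

Finally, identify $\cT$ with a bounded domain $\Omega$, and let $q$ be a peak point. We show that an orbit accumulates at $q$; for locally strictly convex points this was done in \cite{GS}. Let $K\subset\cT$ be a closed ball of positive radius. By (T5), almost every geodesic ray meets $\Mod\cdot K$. By rotation invariance and Fubini's theorem, the points of a dense subset of $\cT$ are centers of Teichmüller discs $\D\to\cT$ in which almost every radius meets $\Mod\cdot K$. We let these centers tend to $q$. By point (2) of Proposition \ref{Peak}, every neighborhood of $q$ contains such a radius. Hence there are $\gamma_j\in\Mod$ and $x_j\in K$ with $\gamma_j(x_j)\to q$. By point (1) of the same proposition, $\gamma_j\to q$ locally uniformly. If $\partial\Omega$ were continuous near $q$, Proposition \ref{Loc} would make $\cT$ holomorphically contractible on compact sets, which we have excluded.
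\end{proof}

\end{document}
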